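\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\jj}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bfX}{\mathbf{X}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Radiative instability of columnar vortices\\ in a stably stratified fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectrum of the inviscid Boussinesq equations linearized at a vertical columnar vortex. We prove that the vortex is linearly unstable as soon as the buoyancy frequency exceeds an explicit threshold determined by its profile. This applies in particular to the Lamb--Oseen vortex, which is spectrally stable without stratification. Every sufficiently large vertical wavenumber is unstable, and the number of unstable eigenvalues tends to infinity with the wavenumber. We then deduce nonlinear instability for any vertical period. The unstable eigenvalues come from a solvable model in which the vorticity is concentrated on the axis and acts only through a boundary condition.
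\end{abstract}

\section{Introduction}

The subject of this article is the inviscid Boussinesq system in three dimensions,
\begin{equation}\label{bous}
\p_t u+u\cdot\nabla u+\nabla p=Nb\,e_z,\qquad
\p_t b+u\cdot\nabla b+Nu_z=0,\qquad \nabla\cdot u=0 .
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and $Nb$ is the deviation of the buoyancy from the stable linear profile $N^2z$. The constant $N>0$ is the \emph{buoyancy frequency}. In cylindrical coordinates $(r,\theta,z)$, each field
\begin{equation}\label{vortex}
u=U:=r\Omega(r)e_\theta,\qquad b=0,
\end{equation}
is a steady solution, called a \emph{columnar vortex}. Its vorticity is $\zeta=2\Omega+r\Omega'$. We call the vortex \emph{linearly unstable} if the linearization of \eqref{bous} at \eqref{vortex} has an eigenvalue with positive real part.

For a homogeneous fluid ($N=0$) the stability question goes back to Kelvin \cite{kelvin}. Gallay and Smets \cite{gs1,gs2} proved that a large class of vortices with decreasing vorticity, including the Lamb--Oseen and Kaufmann--Scully vortices, have no unstable eigenvalues. Albritton and O\.za\'nski \cite{ao} constructed unstable modes for columns with an axial flow.

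A stable stratification might be expected to add stability. However, it also allows the fluid to carry internal gravity waves, and a vortex can lose stability by emitting waves. This \emph{radiative instability} was found by Broadbent and Moore \cite{bm} for sound and by Ford \cite{ford} for shallow water. For stratified vortices it was predicted by Schecter and Montgomery \cite{sm} and by Le Diz\`es and Billant \cite{lb,bl}; see also \cite{rlm}. These works rely on formal asymptotics and on numerics. We are not aware of a proof for any smooth vortex with decreasing vorticity. One difficulty is that emission competes with the damping at the critical radius, where the wave rotates with the fluid \cite{sm}. Another is that the core carries waves of its own, and may contain further singular layers.

In Section~\ref{sect-model} we describe the vortices and state the main result, Theorem~\ref{main}. Here is what it gives for the Lamb--Oseen vortex $\zeta=2\Omega(0)e^{-r^2}$. If $N\ge0.39\,\Omega(0)$, then for \emph{every} sufficiently large vertical wavenumber $k$ there are growing modes proportional to $e^{\jj(\theta+kz-\omega t)}$, and their number tends to infinity with $k$. Their frequencies are
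\[
\omega=\frac{N^2h^2}{\Omega(0)k^2},\qquad \text{with $\Im h$ close to }\frac{\log2}{8}.
\]
No monotonicity or smallness is needed in general: any smooth vortex with suitably decaying vorticity which does not vanish on the axis is unstable for large $N$ (Remark~\ref{rem-all}). The theorem is proved in Section~\ref{sect-proof}. In Section~\ref{sect-nonlinear} we obtain nonlinear instability.

The strategy has a parallel in the work of Boussa\"id, Cacciapuoti, Carlone, Comech, Noja and Posilicano \cite{bcccnp} on the nonlinear Dirac equation. There the interaction is concentrated at a point, so that eigenvalues are found by matching explicit outgoing waves through a boundary condition at that point. Instability appears when a mode embedded into the essential spectrum is coupled to those waves. We show that a smooth vortex produces such a point interaction by itself. For frequencies of order $k^{-2}$ the critical radius is of order $k$. On that scale the vorticity shrinks to the axis, the damping disappears, and all that remains of the core is one real parameter in a boundary condition at the origin. The resulting model is unstable for every value of this parameter.

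The picture of waves trapped between the core and the critical radius, and amplified at the latter, is due to \cite{lb,bl}. The differential equation of our model also describes sound on a potential vortex, whose instability in the presence of an inner wall was studied in \cite{occ,mos}.

Let us also say what is not proved. We do not show that the threshold for $N$ is optimal, and we do not identify the largest growth rate.

\section{Columnar vortices in the Boussinesq model}\label{sect-model}

\subsection{Columnar vortices}

We assume that $\zeta$ is a smooth radial function on $\R^2$ and that, for some $\delta\in(0,1)$ and all multi-indices $\alpha$,
\begin{equation}\label{decay}
|\p^\alpha\zeta(x)|\le K_\alpha(1+|x|)^{-2-\delta-|\alpha|}.
\end{equation}
Then $\Omega(r)=\int_0^1\zeta(\tau r)\tau\,d\tau$ is also smooth on $\R^2$, and $\zeta(0)=2\Omega(0)$. With $\Gamma=\int_0^\infty\zeta\,r\,dr$, one has
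\begin{equation}\label{asympt}
(r\p_r)^j(r^2\Omega-\Gamma)=O(r^{-\delta}),\qquad r\to\infty,\quad j\ge0.
\end{equation}
Except in Remark~\ref{rem-all}, we also assume that
\begin{equation}\label{positive}
\Omega(r)>0\quad\text{for all }r\ge0,\qquad\Gamma>0.
\end{equation}
In particular, $\zeta/\Omega\to0$ at infinity.

\begin{definition}\label{def-adm}
An integer $m\ge1$ is \emph{admissible} in either of the following cases.
\begin{enumerate}
\item[(I)] The function $m^2\Omega-2\zeta$ has a zero, and its largest zero $r_m$ is positive and simple.
\item[(II)] The function $m^2\Omega-2\zeta$ is positive on $[0,\infty)$. In this case we set $r_m=0$.
\end{enumerate}
For admissible $m$, we define
\[
N_m=m\max_{r\ge r_m}\Omega(r).
\]
\end{definition}

Every $m$ with $m^2>2\sup(\zeta/\Omega)$ is admissible, so each vortex has admissible numbers. The function $\Omega-2\zeta$ is negative at $r=0$ and positive for large $r$. Hence $m=1$ is admissible unless the last zero of this function is degenerate.

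\begin{remark}\label{rem-examples}
If $(\zeta/\Omega)'<0$ for $r>0$, then $m=1$ is admissible, $\Omega$ is decreasing, and $N_1=\Omega(r_1)<\Omega(0)$. In \cite{gs1} it is assumed that $\zeta$ is positive and decreasing and that $J=2\Omega\zeta/(\Omega')^2$ satisfies $J'<0$. Since $J=2r^2y/(2-y)^2$ with $y=\zeta/\Omega\in(0,2)$, this implies $y'<0$. So $m=1$ is admissible for all vortices of \cite{gs1} that satisfy \eqref{decay}.

For the Lamb--Oseen vortex, $x=r_1^2$ is the positive root of $e^x=1+4x$. Thus $x>2.32$ and $N_1=4\Omega(0)/(1+4x)<0.39\,\Omega(0)$. For the Kaufmann--Scully vortex $\Omega=\Omega(0)/(1+r^2)$, one finds $N_1=\Omega(0)/4$.
\end{remark}

\subsection{Spectrum of the linearization operator}

Put $u=U+v$ and $w=(v,b)$. Let $\PP$ be the Leray projection, acting as the identity on $b$. Then \eqref{bous} becomes
\begin{equation}\label{pert}
\p_tw=\cL w-\PP(v\cdot\nabla w),\qquad
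\cL w=-\PP\big(U\cdot\nabla v+v\cdot\nabla U-Nb\,e_z,\ U\cdot\nabla b+Nv_z\big).
\end{equation}
Let $m\in\Z$, $k\in\R$, and let $q\ge0$ be even. We denote by $\bfX^q_{m,k}$ the Hilbert space of complex fields $w$ with $\nabla\cdot v=0$ whose cylindrical components are $e^{\jj(m\theta+kz)}$ times functions of $r$. The norm is $\|(1-\Delta)^{q/2}w\|_{L^2(\R^2)}$, which does not depend on $z$. The compactness used in the next lemma was observed for $N=0$ in \cite{gs1,gs2}.

\begin{lemma}\label{lemma-fredholm}
The operator $\cL$ is bounded on $\bfX^q_{m,k}$. Its spectrum outside $\jj\R$ consists of isolated eigenvalues of finite algebraic multiplicity. These eigenvalues and their eigenfunctions do not depend on $q$.
\end{lemma}

\begin{proof}
On $\bfX^q_{m,k}$ one has $\cL=-\PP(M_0+M_1)$, where
\[
M_0w=\big(\jj m\Omega v+2\Omega\,e_z\times v-Nb\,e_z,\ \jj m\Omega b+Nv_z\big),\qquad
M_1w=(r\Omega'v_re_\theta,\,0).
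\]
In Cartesian components these are smooth bounded matrices whose derivatives vanish at infinity. The matrix $M_0$ is skew-Hermitian. The relation $(rv_r)'=-\jj mv_\theta-\jj krv_z$ bounds $v_r$ in $H^1_{\rm loc}(0,\infty)$, and $r\Omega'$ vanishes at $0$ and at $\infty$. Hence $M_1$ is compact on $\bfX^0_{m,k}$.

By Rellich's theorem, the commutator of $(1-\Delta)^{q/2}$ with $M_0+M_1$ is compact from $\bfX^q_{m,k}$ to $L^2$. So, for each $q$, the operator $\cL$ is the sum of a bounded skew-adjoint operator and a compact one. Therefore $\cL-\lambda$ is Fredholm of index zero for $\Re\lambda\neq0$, and the analytic Fredholm theorem gives the second statement.

Since $\bfX^q_{m,k}$ is dense in $\bfX^0_{m,k}$, the codimension of the range of $\cL-\lambda$ in the former space is at least as large as in the latter. The same inequality then holds for the dimensions of the kernels. One kernel contains the other, so they coincide.
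\end{proof}

\begin{theorem}\label{main}
Assume \eqref{decay} and \eqref{positive}. Let $m$ be admissible and let $N>N_m$.
\begin{enumerate}
\item For each $\eta\in(0,1/20)$ there is $H=H(m,\eta)>2$ with the following property. For every $h_0\ge H$ and all sufficiently large $k$, the operator $\cL$ on $\bfX^0_{m,k}$ has an eigenvalue $\lambda=-\jj\omega$ with
\begin{equation}\label{eigen}
\omega=\frac{N^2h^2}{m\Gamma k^2},\qquad|\Re h-h_0|<1,\qquad\Big|\Im h-\frac{\log2}{8}\Big|<\eta .
\end{equation}
In particular, $\Re\lambda>0$.
\item The number of distinct eigenvalues of $\cL$ on $\bfX^0_{m,k}$ with positive real part tends to infinity as $k\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem-all}
The vortices excluded by \eqref{positive} are covered by the classical centrifugal instability \cite{synge}, provided that $\zeta(0)\ne0$. Indeed, after a reflection we may assume that $\Omega(0)>0$. If \eqref{positive} fails, then $r^2\Omega$ is somewhere positive and decreasing, so $\Omega\zeta<0$ on an interval. For $m=0$ and $\omega=\jj\gamma$, $\gamma>0$, the system \eqref{system} below reads
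\[
-r\Big(\frac{\xi'}{r}\Big)'+k^2\,\frac{\gamma^2+2\Omega\zeta}{N^2+\gamma^2}\,\xi=0 .
\]
The left-hand side defines a selfadjoint operator in $L^2(\R_+,dr/r)$ with strictly positive essential spectrum. It is positive for large $\gamma$. For a fixed small $\gamma$ and all large $k$, it has negative spectrum. So its lowest eigenvalue vanishes for some $\gamma>0$. Together with Theorem~\ref{main}, this shows that \emph{every} vortex satisfying \eqref{decay} and $\zeta(0)\neq0$ is linearly unstable for large $N$.
\end{remark}

\section{Proof of Theorem~\ref{main}}\label{sect-proof}

\subsection{Reduction to ordinary differential equations}

Let $\Im\omega>0$, and denote $\sigma(r)=\omega-m\Omega(r)$. Then $\sigma$ and $N^2-\sigma^2$ are bounded away from zero. For fields proportional to $e^{\jj(m\theta+kz-\omega t)}$, the linearized equations are
\begin{gather*}
-\jj\sigma v_r-2\Omega v_\theta=-p',\qquad-\jj\sigma v_\theta+\zeta v_r=-\jj mp/r,\qquad-\jj\sigma v_z=-\jj kp+Nb,\\
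-\jj\sigma b+Nv_z=0,\qquad(rv_r)'+\jj mv_\theta+\jj krv_z=0.
\end{gather*}
They are satisfied by
\begin{equation}\label{fields}
v_r=-\frac{\jj\sigma\xi}{r},\qquad v_\theta=\frac{mp}{r\sigma}-\frac{\zeta\xi}{r},\qquad
v_z=-\frac{k\sigma p}{N^2-\sigma^2},\qquad b=\frac{\jj Nkp}{N^2-\sigma^2},
\end{equation}
if and only if $y=(p,\xi)$ solves
\begin{equation}\label{system}
p'=Ap+B\xi,\qquad\xi'=-Cp-A\xi,
\end{equation}
where
\[
A=\frac{2m\Omega}{r\sigma},\qquad B=\frac{\sigma^2-2\Omega\zeta}{r},\qquad C=\frac{k^2r}{N^2-\sigma^2}-\frac{m^2}{r\sigma^2}.
\]

Near the axis we use the following standard fact. Consider a system $x\,dy/dx=(T+R(x))y$ on $(0,x_0]$, where the $2\times2$ matrix $T$ has eigenvalues $\pm m$ and $|R(x)|\le Kx^2$. If $Te=me$, there is a solution $y=x^m\tilde y$ determined by the Volterra equation
\begin{equation}\label{volterra}
\tilde y(x)=e+\int_0^x(x/x')^{T-m}R(x')\tilde y(x')\,\frac{dx'}{x'} .
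\end{equation}
The factor $(x/x')^{T-m}$ is bounded. So $\tilde y$ depends continuously on $(T,e,R)$ and holomorphically on holomorphic parameters. Moreover, $|\tilde y|$ is comparable to $|e|$, with constants depending only on $m$, $|T|$, $K$ and $x_0$.

The system \eqref{system} has this form with $x=r$ and $e=\big(\sigma(0)(\sigma(0)+2\Omega(0))/m,\,1\big)$. We call the corresponding solution, and its nonzero multiples, \emph{regular}. For a regular solution the fields \eqref{fields} are bounded near the axis and $p=O(r^m)$, so the linearized equations hold across the axis in the sense of distributions. Thus $-\jj\omega$ is an eigenvalue of $\cL$ on $\bfX^0_{m,k}$ whenever the regular solution decays exponentially at infinity.

We now rescale:
\begin{equation}\label{scaling}
\ell=\frac{m\Gamma k}{N},\qquad r=\ell s,\qquad\omega=\frac{m\Gamma}{\ell^2}\,\nu=\frac{N^2\nu}{m\Gamma k^2},\qquad\Psi=\frac p\sigma,\qquad V=\sigma\xi .
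\end{equation}
Denote $W(s)=\ell^2\Omega(\ell s)/\Gamma$, $Z(s)=\ell^2\zeta(\ell s)/\Gamma$, and $S=\nu-W$. Then \eqref{system} becomes
\begin{equation}\label{scaled}
s\p_s\Psi=\frac ZS\Psi+\Big(1-\frac{2WZ}{m^2S^2}\Big)V,\qquad
s\p_sV=\Big(m^2-\frac{s^2S^2}{1-S^2/(k\ell)^2}\Big)\Psi-\frac ZSV .
\end{equation}
By \eqref{decay} and \eqref{asympt}, $W=s^{-2}(1+O((\ell s)^{-\delta}))$ and $Z=O(\ell^{-\delta}s^{-2-\delta})$. Also $|S|\ge\Im\nu$. So, as $k\to\infty$, the coefficients converge locally uniformly in $s>0$ and $\Im\nu>0$. They also converge locally uniformly in $s>0$ when $\nu=0$. The limiting system is $V=s\p_s\Psi$ together with
\begin{equation}\label{model}
(s\p_s)^2\Psi+\big((\nu s-s^{-1})^2-m^2\big)\Psi=0,\qquad s>0 .
\end{equation}

\begin{lemma}\label{lemma-out}
\begin{enumerate}
\item For $\Im\nu\ge0$, $\nu\ne0$, equation \eqref{model} has a unique solution such that $f(s,\nu)=s^{-1/2}e^{\jj\nu s}(1+o(1))$ as $s\to\infty$. Both $f$ and $\p_sf$ are continuous in $\nu$ and holomorphic for $\Im\nu>0$.
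\item For $\nu$ in a compact subset of $\{\Im\nu>0\}$ and large $k$, the system \eqref{scaled} has an exponentially decaying solution which is holomorphic in $\nu$. It converges to $(f,s\p_sf)$ as $k\to\infty$, uniformly in $\nu$ and locally uniformly in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\chi=\big(s^{1/2}\Psi,\ s^{-1/2}(V+\Psi/2)\big)$ and $\nu_k=\nu\,(1-\nu^2/(k\ell)^2)^{-1/2}$. For $s\ge1$, the system \eqref{scaled} takes the form
\[
\p_s\chi=(T_k+R_k(s))\chi,\qquad T_k=\begin{bmatrix}0&1\\-\nu_k^2&0\end{bmatrix},\qquad R_k=O(s^{-2})
\]
uniformly in $k$. Equation \eqref{model} has the same form with $\nu_\infty=\nu$. We write $\chi=e^{\jj\nu_ks}\tilde\chi$ and solve
\[
\tilde\chi(s)=\begin{bmatrix}1\\ \jj\nu_k\end{bmatrix}-\int_s^\infty e^{(T_k-\jj\nu_k)(s-s')}R_k(s')\tilde\chi(s')\,ds'
\]
by iteration. The exponential is bounded when $\Im\nu_k\ge0$, so both statements follow by dominated convergence.
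\end{proof}

\subsection{The model with concentrated vorticity}

In the variable $x=1/s$, the function $s^{-1/2}\Psi$ solves an equation of the form $\p_x^2G+(1+O(x^{-2}))G=0$. Hence \eqref{model} has a basis of solutions $\psi_\pm(s,\nu)$, entire in $\nu$, such that
\begin{equation}\label{jost}
\big(s^{-1/2}\psi_\pm,\ s^{3/2}\p_s\psi_\pm\big)=(1,\mp\jj)\,e^{\pm\jj/s}+o(1),\qquad s\to0 .
\end{equation}
For $\vartheta\in\R$, we impose at the origin the boundary condition that $\Psi$ be a multiple of
\begin{equation}\label{bc}
\varphi_\vartheta=e^{\jj\vartheta}\psi_++e^{-\jj\vartheta}\psi_- .
\end{equation}
The eigenvalues of this model in $\{\Im\nu>0\}$ are the zeros of the Wronskian
\[
D_\vartheta(\nu)=s\,(\varphi_\vartheta\,\p_sf-f\,\p_s\varphi_\vartheta).
\]

\begin{lemma}\label{lemma-model}
For each $\eta\in(0,1/20)$ there is $H>2$ such that, for all $\vartheta\in\R$ and $h_0\ge H$, the function $h\mapsto D_\vartheta(h^2)$ has an isolated zero in the rectangle
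\begin{equation}\label{rect}
|\Re h-h_0|<1,\qquad|\Im h-\tfrac18\log2|<\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let first $\nu=h^2$ with $h>0$. We make the Liouville transformation
\[
\tau=\sqrt2\,\big(hs^{1/2}-s^{-1/2}\big)\in\R,\qquad\Psi=(\tau^2+8h)^{-1/4}\chi(\tau).
\]
One has $\tau^2/2=\nu s+s^{-1}-2h$ and $s\p_s\tau=\frac12(\tau^2+8h)^{1/2}$. Equation \eqref{model} becomes
\begin{equation}\label{weber}
\chi''+(\tau^2+Q)\chi=0,\qquad Q=-\frac{4m^2}{\tau^2+8h}+\frac{\tau^2-16h}{4(\tau^2+8h)^2}.
\end{equation}
We consider \eqref{weber} on the real line for all $h$ with $\Re h>0$. Then $|\tau^2+8h|\ge(\tau^2+8|h|)/\sqrt2$, so $\|Q\|_{L^1(\R)}=O(|h|^{-1/2})$.

For $Q=0$, the even and odd solutions $\chi_e,\chi_o$ are multiples of $\tau^{1/2}J_{\mp1/4}(\tau^2/2)$ for $\tau>0$. We normalize them so that, as $\tau\to+\infty$,
\[
\tau^{1/2}\chi_e=\cos(\tau^2/2-\pi/8)+o(1),\qquad\tau^{1/2}\chi_o=\cos(\tau^2/2-3\pi/8)+o(1).
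\]
The combination $\sqrt2e^{-\jj\pi/8}(\chi_e-e^{-\jj\pi/4}\chi_o)$ then behaves like $\tau^{-1/2}e^{\jj\tau^2/2}$ at $+\infty$. At $-\infty$ it behaves like $|\tau|^{-1/2}(\sqrt2e^{-\jj\tau^2/2}-\jj e^{\jj\tau^2/2})$.

Since $\chi_e$ and $\chi_o$ are bounded, variation of constants gives a solution of \eqref{weber} with the same behavior at $+\infty$ and with
\[
|\tau|^{1/2}\chi=\alpha(h)e^{-\jj\tau^2/2}+\beta(h)e^{\jj\tau^2/2}+o(1),\qquad\tau\to-\infty .
\]
The coefficients are holomorphic for $\Re h>0$, and
\begin{equation}\label{ab}
\alpha(h)=\sqrt2+O(|h|^{-1/2}),\qquad\beta(h)=-\jj+O(|h|^{-1/2}),\qquad|h|\to\infty .
\end{equation}

For $h>0$ we return to the variable $s$. Comparison at $s=\infty$ gives $f=\sqrt2\,he^{2\jj h}(\tau^2+8h)^{-1/4}\chi$. Comparison at $s=0$ then gives $f=h\big(\alpha e^{4\jj h}\psi_-+\beta\psi_+\big)$. By \eqref{jost}, $s(\psi_+\p_s\psi_--\psi_-\p_s\psi_+)=2\jj$. Therefore
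\begin{equation}\label{evans}
D_\vartheta(h^2)=2\jj h\big(e^{\jj\vartheta}\alpha(h)e^{4\jj h}-e^{-\jj\vartheta}\beta(h)\big).
\end{equation}
Both sides are holomorphic in the open first quadrant and continuous up to the half-line $h>0$, where they agree. So \eqref{evans} holds in the whole quadrant.

If $\alpha$ and $\beta$ are replaced by their limits, the bracket in \eqref{evans} equals $-\jj e^{-\jj\vartheta}\big(e^{4\jj(h-h_j)}-1\big)$, where
\[
h_j=\frac{\pi j}2-\frac\pi8-\frac\vartheta2+\frac{\jj\log2}{8},\qquad j\in\Z .
\]
Choose $j$ with $|\Re h_j-h_0|\le\pi/4$. By \eqref{ab} and Rouch\'e's theorem, $D_\vartheta(h^2)$ has exactly one zero in the disc $|h-h_j|<\eta$, provided that $h_0\ge H$ with $H$ independent of $\vartheta$. This disc lies in \eqref{rect}.
\end{proof}

\subsection{The vortex core as a boundary condition}

In this subsection $\nu$ belongs to a fixed compact set $\cK\subset\{\Im\nu>0\}$, and $k$ is large. The letter $c$ denotes positive constants. These constants, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, are independent of $k$ and of $\nu\in\cK$. In particular,
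\[
|\omega|\asymp\Im\omega\asymp k^{-2}.
\]

We mark the coefficients of \eqref{system} at $\omega=0$ with a superscript $0$:
\[
A^0=-\frac2r,\qquad B^0=\frac{\Omega\,(m^2\Omega-2\zeta)}r,\qquad C^0=C_*-\frac1{r\Omega^2},\qquad C_*:=\frac{k^2r}{N^2-m^2\Omega^2}.
\]
By Definition~\ref{def-adm} and the assumption $N>N_m$, both $B^0$ and $C_*$ are positive for $r>r_m$. There we set
\[
\mu=(B^0C_*)^{1/2},\qquad g=(C_*/B^0)^{1/4},\qquad a=A^0+g'/g,\qquad Y=(gp,\ \xi/g).
\]
The system \eqref{system} becomes
\begin{equation}\label{wkb}
Y'=\begin{bmatrix}a&\mu\\-\mu&-a\end{bmatrix}Y+EY,\qquad
E=\begin{bmatrix}A-A^0&\mu(B-B^0)/B^0\\-\mu(C-C_*)/C_*&A^0-A\end{bmatrix}.
\end{equation}
For a constant $\Lambda\ge1$, define
\[
r_0=r_m+\Lambda k^{-2/3}\quad\text{in case (I)},\qquad r_0=\Lambda k^{-1}\quad\text{in case (II)}.
\]

\begin{lemma}\label{lemma-wkb}
There are $\Lambda\ge1$ and $s_0>0$ such that the following holds for large $k$. Let $Y$ solve \eqref{wkb} with $\nu\in\cK$, and let $Y^0$ solve \eqref{wkb} with $\omega=0$ and $|Y^0(r_0)|=1$. Then
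\[
|Y^0(r)|\asymp1,\qquad|Y(r)-Y^0(r)|\lesssim|Y(r_0)-Y^0(r_0)|+\frac{1+r}k,\qquad r_0\le r\le s_0\ell .
\]
\end{lemma}

\begin{proof}
For small $s_0$, on this interval one has $|\omega|\le\Omega/2$, $kr\Omega\gtrsim1$, and $|\omega|/\Omega\lesssim(1+r)^2/k^2$. Consequently,
\[
|A-A^0|\lesssim\frac{|\omega|}{r\Omega},\qquad|B-B^0|\lesssim\frac{|\omega|\Omega}r,\qquad\frac{|C-C^0|}{C_*}\lesssim\frac{|\omega|}\Omega .
\]
Let $E^0$ be the value of $E$ at $\omega=0$. Its only nonzero entry is $\mu/(r\Omega^2C_*)$. Note that $a$ and $\mu/k$ do not depend on $k$. With $d=r-r_m$, we obtain from \eqref{decay} and \eqref{asympt} the following bounds, up to constant factors:
\[
\begin{array}{l|ccccc}
&\mu\ (\text{two-sided})&|a/\mu|&|(a/\mu)'|&|E^0|&|E-E^0|\\ \hline
d\ge1&kr^{-2}&rk^{-1}&k^{-1}&k^{-1}&k^{-1}\\
d\le1,\text{ case (I)}&kd^{1/2}&k^{-1}d^{-3/2}&k^{-1}d^{-5/2}&k^{-1}&k^{-1}d^{-1/2}\\
d\le1,\text{ case (II)}&k&k^{-1}d^{-1}&k^{-1}d^{-2}&k^{-1}d^{-2}&k^{-1}
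\end{array}
\]
We fix $\Lambda$ large and $s_0$ small so that $|a/\mu|\le1/2$ on $[r_0,s_0\ell]$. The integrals of $|(a/\mu)'|$ and $|E^0|$ over this interval are bounded uniformly in $k$, and $\int_{r_0}^r|E-E^0|\lesssim(1+r)/k$.

For a real solution of \eqref{wkb} with $E$ omitted, the quantity $F=|Y|^2+2(a/\mu)Y_1Y_2$ satisfies $F\asymp|Y|^2$ and $F'=2(a/\mu)'Y_1Y_2$. So the propagator of that system is uniformly bounded in both directions. By Duhamel's formula and Gronwall's inequality, the same is true for the system with $E=E^0$. A second application, with the perturbation $E-E^0$, gives the estimate for $Y-Y^0$.
\end{proof}

The next lemma says that the core reflects waves without loss and with a phase independent of $\nu$. In case (I) the region $r<r_m$ may contain trapped waves, as well as points where $m\Omega=N$. We control it by a single flux inequality.

\begin{lemma}\label{lemma-core}
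There is a unit vector $Y_*\in\R^2$ such that, for large $k$, the regular solution can be normalized by $Y_*\cdot Y(r_0)=1$. With this normalization it is holomorphic in $\nu$, and $Y(r_0)\to Y_*$ as $k\to\infty$, uniformly in $\nu\in\cK$.
\end{lemma}

\begin{proof}
It suffices to show that the complex line spanned by $Y(r_0)$ converges, uniformly in $\nu$, to the line spanned by a fixed real vector.

In case (II), put $x=kr\in(0,\Lambda]$. The system \eqref{system} has the form considered in \eqref{volterra}, with uniform bounds. As $k\to\infty$, its data converge to real limits independent of $\nu$. Since $g(r_0)$ also has a positive limit, the claim follows. From now on we consider case (I).

We fix $0<\rho_1<\rho_2<r_m$ such that $N-m\Omega\ge c$ and $B^0\le-c(r_m-r)$ on $[\rho_1,r_m]$. We denote $n=|\xi|^2+k^2|p|^2$, so that $|p\bar\xi|\le n/(2k)$. By \eqref{system},
\begin{equation}\label{flux}
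(p\bar\xi)'=2\jj(\Im A)\,p\bar\xi+B|\xi|^2-\bar C|p|^2 .
\end{equation}

\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{step1}
-\Im(p\bar\xi)(r)\gtrsim k^{-2}\int_{\rho_1}^rn,\qquad\rho_1\le r\le r_m .
\end{equation}
Set $P=mp/|\sigma|^2$ and $\kappa=kr|\sigma|^2/(m|N^2-\sigma^2|)$. The imaginary part of \eqref{flux} reads
\[
-\Im(p\bar\xi)'=\frac{2\Im\omega}r\,G,\qquad
G=(m\Omega-\Re\omega)\big(|\xi|^2+(1+\kappa^2)|P|^2\big)+2\Omega\Re(P\bar\xi).
\]
On $[0,r_m]$ one has $\Omega\asymp|\sigma|\asymp1$. Since $m\ge1$, it follows that
\[
G\ge c\big(|\xi+P|^2+\kappa^2|P|^2\big)-|\omega|\big(|\xi|^2+|P|^2\big).
\]
Thus $G\gtrsim-|\omega||y|^2$ on the whole interval, and $G\gtrsim|y|^2+\kappa^2|p|^2$ wherever $\kappa\gtrsim1$.

Let $\varrho=|N^2-\sigma(0)^2|^{1/2}/k$, so that $0<\varrho\lesssim1/k$. Note that $\sigma(r)^2-\sigma(0)^2=O(r^2)$. For $\varrho/2\le r\le r_m$ this gives
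\[
\kappa\gtrsim\frac{kr}{k^2\varrho^2+r^2}\gtrsim1 .
\]
For $r\le\varrho$ it gives $|N^2-\sigma^2|\asymp k^2\varrho^2$. Hence \eqref{volterra} applies with uniform constants in the variable $x=r/\varrho\in(0,1]$, and $|y(r)|\asymp(r/\varrho)^m|y(\varrho)|$ there. Splitting the integral at $\varrho/2$, we get
\[
\int_0^\varrho G\,\frac{dr}r\ge\big(c-O(|\omega|)\big)|y(\varrho)|^2\ge0 .
\]
Moreover, $G\ge0$ on $[\varrho,\rho_1]$. On $[\rho_1,r_m]$ one has $\kappa\gtrsim k$, and so $G\gtrsim n$. Since $p\bar\xi\to0$ as $r\to0$, integration gives \eqref{step1}.

\smallskip\noindent\emph{Step 2.} We claim that
\begin{equation}\label{step2}
\Re(p\bar\xi)\le0\quad\text{on }[\rho_2,\,r_m-k^{-1}].
\end{equation}
On $[\rho_1,r_m-k^{-1}]$ one has $\Re B\le-c(r_m-r)$, $\Re C\ge ck^2$, and $\Im A=O(k^{-2})$. The real part of \eqref{flux} gives
\[
\Re(p\bar\xi)'\le-c\big((r_m-r)|\xi|^2+k^2|p|^2\big).
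\]
So it is enough to prove \eqref{step2} at $\rho_2$.

Suppose that $\Re(p\bar\xi)(\rho_2)>0$, and let $I(r)=\int_r^{\rho_2}n$. For $r\in[\rho_1,\rho_2]$ we have
\[
cI(r)\le\Re(p\bar\xi)(r)\le\frac{n(r)}{2k}=-\frac{I'(r)}{2k}.
\]
Hence $I(\rho_3)\le e^{-ck}I(\rho_1)$, where $\rho_3=(\rho_1+\rho_2)/2$. In particular, there is $r\in[\rho_3,\rho_2]$ with $n(r)\lesssim e^{-ck}I(\rho_1)$. At this point \eqref{step1} yields
\[
k^{-2}\big(I(\rho_1)-I(\rho_3)\big)\lesssim\frac{n(r)}k\lesssim e^{-ck}I(\rho_1).
\]
Since $I(\rho_1)>0$, this is impossible for large $k$.

\smallskip\noindent\emph{Step 3.} Put $\tau=k^{2/3}(r-r_m)$ and $\tilde p=k^{4/3}p$. Locally uniformly in $\tau\in\R$ and uniformly in $\nu\in\cK$, the system \eqref{system} converges to
\[
\p_\tau\tilde p=c_1\tau\xi,\qquad\p_\tau\xi=-c_2\tilde p,\qquad c_1=(B^0)'(r_m)>0,\quad c_2=k^{-2}C_*(r_m)>0 .
\]
Take any sequences $k_j\to\infty$ and $\nu_j\in\cK$, and normalize the regular solutions by $|(\tilde p,\xi)|=1$ at $\tau=0$. A subsequence converges to a nonzero solution of the limiting system.

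By \eqref{step2}, the limit satisfies $\p_\tau|\xi|^2\ge0$ for $\tau<0$, so it is bounded as $\tau\to-\infty$. It also solves the Airy equation $\p_\tau^2\xi+c_1c_2\tau\xi=0$. Hence $\xi$ is a multiple of $\mathrm{Ai}(-(c_1c_2)^{1/3}\tau)$. Thus the line spanned by $(\tilde p,\xi)$ at $\tau=\Lambda$ converges to a fixed real line. Finally, $Y=g^{-1}(k^{-4/3}g^2\tilde p,\ \xi)$ and $k^{-4/3}g(r_0)^2\to(c_2/(c_1\Lambda))^{1/2}$, so the same is true for $Y(r_0)$.
\end{proof}

\subsection{Convergence to the model}

We now prove Part 1 of Theorem~\ref{main}. Take $H$ from Lemma~\ref{lemma-model}, and let $h_0\ge H$. Let $\cK$ be the image of the closure of the rectangle \eqref{rect} under $h\mapsto h^2$. It is a compact subset of $\{\Im\nu>0\}$. Suppose that there is a sequence $k\to\infty$ along which $\cL$ has no eigenvalue of the form \eqref{eigen}.

Let $Y$ be the regular solution normalized as in Lemma~\ref{lemma-core}. Let $Y^0$ be the real solution with $\omega=0$ and $Y^0(r_0)=Y_*$. By Lemmas~\ref{lemma-wkb} and~\ref{lemma-core}, for each $s\in(0,s_0]$,
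\begin{equation}\label{close}
|Y^0(\ell s)|\asymp1,\qquad\limsup_{k\to\infty}\,\sup_{\nu\in\cK}|Y(\ell s)-Y^0(\ell s)|\lesssim s,
\end{equation}
with constants independent of $s$. In the variables \eqref{scaling} one has $Y=(g\sigma\Psi,\ V/(g\sigma))$. By \eqref{asympt}, at $r=\ell s$,
\begin{equation}\label{gsigma}
g\sigma\to-s^{-1/2}(1-\nu s^2),\qquad k\to\infty .
\end{equation}
So the corresponding solutions $(\Psi,V)$ of \eqref{scaled} are bounded at a fixed small $s$, uniformly in $k$ and $\nu$.

By Montel's theorem and the convergence of the coefficients of \eqref{scaled}, we may pass to a subsequence with the following two properties. The regular solutions converge to $(\varphi,s\p_s\varphi)$, locally uniformly in $s>0$ and in the interior of $\cK$, where $\varphi(\cdot,\nu)$ solves \eqref{model}. The solutions corresponding to $Y^0$ converge to $(\varphi^0,s\p_s\varphi^0)$, where $\varphi^0$ solves \eqref{model} with $\nu=0$.

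By \eqref{close}, $\varphi^0$ is real and nonzero. Hence $\varphi^0=c\,\varphi_\vartheta(\cdot,0)$ for some $c>0$ and $\vartheta\in\R$; see \eqref{bc}. By \eqref{close} and \eqref{gsigma},
\[
\big(s^{-1/2}(\varphi-\varphi^0),\ s^{3/2}\p_s(\varphi-\varphi^0)\big)\to0,\qquad s\to0 .
\]
The leading terms in \eqref{jost} do not depend on $\nu$. We conclude that $\varphi(\cdot,\nu)=c\,\varphi_\vartheta(\cdot,\nu)$ for all $\nu$ in the interior of $\cK$, with the same $c$ and $\vartheta$.

Consider the determinant formed at $s=1$ by the regular solution and the decaying solution from Lemma~\ref{lemma-out}. It is holomorphic in $\nu$ and converges locally uniformly to $cD_\vartheta(\nu)$. By Lemma~\ref{lemma-model} and Hurwitz's theorem, for large $k$ in our subsequence it vanishes at some $\nu=h^2$ with $h$ in \eqref{rect}. For this $\nu$ the regular solution decays exponentially, so $-\jj\omega$ is an eigenvalue of $\cL$. This contradiction proves Part 1.

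Part 2 follows by applying Part 1 to any finite number of the disjoint rectangles with $h_0=H,\,H+2,\,H+4,\dots$. \qed

\section{Nonlinear instability}\label{sect-nonlinear}

\noindent{\bf Model.} We fix any $L>0$ and consider \eqref{pert} on $\R^2\times(\R/L\Z)$. Since $U$ is bounded together with all its derivatives, the classical energy method \cite{majda} gives local solutions in $H^q$ for $q\ge3$, which continue as long as this norm stays bounded. We measure the deviation by $\|b\|_{L^2}$, which vanishes on all columnar vortices and their translates.

\begin{theorem}\label{thm-nonlinear}
Under the assumptions of Theorem~\ref{main}, let $L>0$ and let $q\ge4$ be even. There is $\delta_0>0$ such that, for every small $\varepsilon>0$, equation \eqref{pert} has a real solution $w=(v,b)\in C([0,T_\varepsilon],H^q)$ with $T_\varepsilon=O(|\log\varepsilon|)$ and
\[
\|w(0)\|_{H^q}\le\varepsilon,\qquad\|b(T_\varepsilon)\|_{L^2}\ge\delta_0 .
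\]
\end{theorem}

\begin{proof}
We use Grenier's method of high-order approximate solutions \cite{grenier}. We solve for the correctors backward in time, so that the mode need not be the most unstable one.

\smallskip\noindent{\bf Linearized equation.} Let $0<\gamma'<\gamma''$, and let $F(t)$ be a continuous function with values in some $\bfX^{q'}_{m',k'}$ and with norm $O(e^{\gamma''t})$ for $t\le0$. We claim that $(\p_t-\cL)w=F$ has a solution which is $O(e^{\gamma't})$ in the same space for $t\le0$.

By Lemma~\ref{lemma-fredholm}, there is $\beta\in(\gamma',\gamma'')$ such that the line $\Re\lambda=\beta$ does not meet the spectrum of $\cL$. Let $\Pi$ be the Riesz projection onto the spectrum to the right of this line. Since $\cL$ is bounded, $\|e^{t\cL}(1-\Pi)\|\lesssim e^{\beta t}$ for $t\ge0$ and $\|e^{t\cL}\Pi\|\lesssim e^{\beta t}$ for $t\le0$. The required solution is
\[
w(t)=\int_{-\infty}^te^{(t-t')\cL}(1-\Pi)F(t')\,dt'-\int_t^0e^{(t-t')\cL}\Pi F(t')\,dt' .
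\]

\smallskip\noindent{\bf Approximate solution.} By Theorem~\ref{main}, for a large $k\in(2\pi/L)\Z$ there is an eigenvalue $\lambda$ with $\gamma:=\Re\lambda>0$. By Lemma~\ref{lemma-fredholm}, its eigenfunction $\phi$ lies in all the spaces $\bfX^{q'}_{m,k}$. By \eqref{fields}, its $b$-component is nonzero. Put $w_1=\Re(e^{\lambda t}\phi)$. Since $k\neq0$, one has $\|b_1(t)\|_{L^2}=ce^{\gamma t}$ with $c>0$.

Let $\gamma_j=(j+1)\gamma/2$, and let $J\ge2$ be an integer to be chosen below. For $2\le j\le J$ we solve successively
\[
(\p_t-\cL)w_j=-\sum_{i=1}^{j-1}\PP(v_i\cdot\nabla w_{j-i}),\qquad t\le0 .
\]
Each right-hand side is real and has finitely many Fourier modes in $(\theta,z)$. Also $\gamma_i+\gamma_{j-i}=\gamma_j+\gamma/2$. So the claim above gives real solutions with finitely many modes such that
\[
\|w_j(t)\|_{H^{q+2+2(J-j)}}\lesssim e^{\gamma_jt}.
\]
The sum $w^a=w_1+\dots+w_J$ solves \eqref{pert} up to an error which is $O(e^{(J+3)\gamma t/2})$ in $H^q$.

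\smallskip\noindent{\bf Exact solution.} Let $w$ solve \eqref{pert} with $w(t_0)=w^a(t_0)$, where $t_0<0$, and put $\mathcal E=\|w-w^a\|_{H^q}$. The standard energy estimate reads
\[
\frac{d\mathcal E}{dt}\le K\big(1+\|w^a\|_{H^{q+1}}+\mathcal E\big)\mathcal E+O\big(e^{(J+3)\gamma t/2}\big),
\]
where $K$ depends only on $q$, $U$, $N$ and $L$. We fix $J$ with $(J+3)\gamma/2>3K$, and then $t_*<0$ such that $\|w^a\|_{H^{q+1}}\le1$ for $t\le t_*$.

For $t_0\le t\le t_*$, as long as $\mathcal E\le1$, Gronwall's inequality gives $\mathcal E(t)\lesssim e^{(J+3)\gamma t/2}$, with a constant independent of $t_0$ and $t_*$. After decreasing $t_*$, we conclude that for every $t_0<t_*$ the solution exists on $[t_0,t_*]$ and
\[
\|b(t_*)\|_{L^2}\ge ce^{\gamma t_*}-O\big(e^{3\gamma t_*/2}\big)\ge\tfrac12ce^{\gamma t_*}=:\delta_0 .
\]
On the other hand, $\|w(t_0)\|_{H^q}\lesssim e^{\gamma t_0}$. It remains to take $t_0=\gamma^{-1}\log\varepsilon-O(1)$ and to shift time.
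\end{proof}

\end{document}
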